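\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\Sel}{K^{\mathrm{Sel}}}
\newcommand{\Kinv}{K^{\mathrm{inv}}}
\newcommand{\perf}{\mathrm{Perf}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{construction}[definition]{Construction}
\newtheorem{remark}[definition]{Remark}
\newtheorem{question}[definition]{Question}
\theoremstyle{plain}
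\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}

\begin{document}

\title{Bott inversion and Selmer $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $p$-adic Selmer $K$-theory of a connective ring spectrum or a
qcqs scheme is obtained from its algebraic $K$-theory by inverting a single
operator. Neither topological cyclic homology nor $K(1)$-localization enters
the construction. This extends Thomason's description of \'etale $K$-theory by
Bott inversion to the residue characteristic, and gives the direct definition
asked for by Bhatt--Clausen--Mathew. We deduce that Selmer $K$-theory is
universal for descent along the Kummer cover of $\mathbb{G}_m$, and that descent
along this one cover forces \'etale descent for localizing invariants, even in
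characteristic $p$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$; all invariants below are implicitly $p$-completed. This note
concerns Clausen's \emph{Selmer $K$-theory} \cite{Cla},
\[ \Sel = \TC \times_{L_{K(1)} \TC} L_{K(1)} K. \]
On qcqs schemes it agrees in nonnegative degrees with \'etale $K$-theory
\cite[Th.~1.1]{CM}. The pullback glues together two very different descriptions
of the latter. When $p$ is invertible, Thomason \cite{Tho} obtains it by
inverting a Bott element. In characteristic $p$, Geisser--Hesselholt \cite{GH}
obtain it from topological cyclic homology. Bhatt--Clausen--Mathew
\cite[Rem.~2.23]{BCM} ask for a definition of $\Sel$ that involves no gluing.
Inverting the usual Bott element cannot provide one, since $L_{K(1)}K(R)$ only
depends on $R[1/p]$ \cite[Th.~1.1]{BCM}.

Our first result is that Thomason's recipe works in all characteristics once the
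Bott element is replaced by a suitable operator. The nerve of the group scheme
$\Z_p(1) = \mathrm{Spec}\, \Z[\Q_p/\Z_p]$ is the spectrum of a cosimplicial
group ring $\Z[\Lambda^\bullet]$, with $\Lambda^n \cong (\Q_p/\Z_p)^n$. For an
invariant $E$, set
\[ TE(R) = \Omega \fib\big( \Tot E(R[\Lambda^\bullet]) \to E(R) \big). \]
The assembly maps for these group rings give a natural map $\tau \colon E \to
TE$ (Construction~\ref{bott}), and we define
\[ E[\tau^{-1}] = \varinjlim \big( E \xrightarrow{\tau} TE \xrightarrow{\tau}
T^2E \xrightarrow{\tau} \cdots \big). \]

\begin{theorem}\label{mainintro}
Let $R$ be an associative ring, or more generally a connective $E_1$-ring. There
is a natural equivalence
\[ K[\tau^{-1}](R) \simeq \Sel(R) \]
of spectra under $K(R)$. The same holds for every qcqs scheme and for every
$\Z[1/p]$-linear stable $\infty$-category.
\end{theorem}

\begin{example}[The classical Bott element]
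If $R$ is a $\Z[1/p, \zeta_{p^\infty}]$-algebra, then $TK(R) \simeq \Omega^2
K(R)$ and $\tau$ is multiplication by the Bott element $\beta$; see
Proposition~\ref{overO}. So $K[\tau^{-1}](R)$ is Thomason's $K(R)[\beta^{-1}]$.
\end{example}

At the other extreme the colimit stabilizes after one step. This gives a
construction of $\TC$ and of the cyclotomic trace from $K$-theory alone.

\begin{corollary}\label{TCintro}
Let $R$ be a connective $E_1$-ring such that $p$ is nilpotent in $\pi_0 R$. Then
$TK(R) \simeq \TC(R)$, and this equivalence identifies $\tau$ with the
cyclotomic trace.
\end{corollary}

The reason behind Theorem~\ref{mainintro} is as follows. The nontrivial
characters of $\Lambda^n$ all become trivial in characteristic $p$, while in
characteristic zero they are permuted freely by $\Z_p^\times$. Consequently $T$
discards the characteristic $p$ part of the fiber of the cyclotomic trace, and
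on the remainder it imposes cyclotomic descent and multiplies by $\beta$. On the
other hand, $T$ does not change $\TC$. The proof combines the results of
\cite{BCM} with excision \cite{LT} and with the descent theorems of
\cite{CMNN,CM}.

Our second result characterizes $\Sel$ by a descent condition. We say that $E$
satisfies \emph{Kummer descent} at $R$ if it carries the \v{C}ech nerve of
$\Z[t^{\pm 1}] \to \Z[t^{\pm 1/p^\infty}]$, tensored with $R$, to a limit
diagram.

\begin{theorem}\label{descentintro}
Let $E$ be a $p$-complete localizing invariant of $\Z$-linear
$\infty$-categories. Suppose that, on connective $\Z$-algebras, $E$ commutes
with filtered colimits and satisfies Kummer descent.
\begin{enumerate}
\item Every map $K \to E$ of invariants of connective $\Z$-algebras factors
uniquely through $\Sel$.
\item The restriction of $E$ to commutative rings is an \'etale sheaf.
\end{enumerate}
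Moreover, $\Sel$ itself satisfies these hypotheses.
\end{theorem}

In characteristic $p$ the Kummer cover is purely inseparable, and yet by (2) it
accounts for descent along Artin--Schreier covers.

Away from the residue characteristic, Thomason's theorem has motivic analogs due
to Levine \cite{Lev}, Elmanto--Levine--Spitzweck--{\O}stv{\ae}r \cite{ELSO}, and
Bachmann--Elmanto--{\O}stv{\ae}r \cite{BEO}. Annala--Iwasa \cite[Sec.~5.4]{AI}
give a universal property of $\Sel$ on schemes in which \'etale descent is
imposed from the start. In an $\mathbb{A}^1$-invariant setting, Aoki \cite{Aok}
reduces \'etale descent to a Kummer condition together with an Artin--Schreier
condition. Corollary~\ref{TCintro} may be compared with the description of $\TC$
by curves on $K$-theory \cite{BS}, and Proposition~\ref{TCkummer} with the
cosimplicial descent theorem of \cite{DR}. We do not know whether
Theorem~\ref{mainintro} holds for all stable $\infty$-categories; see
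Question~\ref{question}.

\subsection*{Conventions}
Colimits of spectra are formed in $p$-complete spectra, and tensor products are
derived. A \emph{category} is a small, idempotent-complete, stable
$\infty$-category, linear over a connective $E_\infty$-ring $k$ which will be
clear from the context. We write $E(R)$ for $E(\perf(R))$, and $\cR_k$ for the
full subcategory of $k$-linear categories spanned by the $\perf(R)$ with $R$ a
connective $k$-algebra. Maps of invariants of connective $k$-algebras are
natural transformations on $\cR_k$. Localizing invariants are not required to
commute with filtered colimits; they are modules over connective $K$-theory,
cf.~\cite[Sec.~3]{CMNN}.

\section{Proof of Theorem~\ref{mainintro}}

\subsection{The Bott operator}

For a commutative monoid $M$, put $\cC[M] = \cC \otimes \perf(\mathbb{S}[M])$.
If $A$ is an abelian group, then $\cC[A]$ is the colimit of the constant diagram
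with value $\cC$ on $BA$. Let $\cR$ be a full subcategory of $k$-linear
categories which is stable under the operations $\cC \mapsto \cC[A]$. Any
functor $E$ from $\cR$ to $p$-complete spectra then has assembly maps
\[ \Sigma^\infty_+ BA \otimes E(\cC) \to E(\cC[A]), \]
natural in $A$, $\cC$ and $E$. As the target is $p$-complete, we may replace
$BA$ by its $p$-completion.

\begin{construction}[The operator $\tau$]\label{bott}
Let $A^\bullet$ be the \v{C}ech nerve of $\Z \to \Z[1/p]$ in abelian groups, so
that $A^n$ is the pushout over $\Z$ of $n+1$ copies of $\Z[1/p]$. Let $\deg
\colon A^\bullet \to \Z[1/p]$ be the fold map and $\Lambda^\bullet$ its kernel.
Thus $A^n \cong \Lambda^n \oplus \Z[1/p]$ and
\[ \Lambda^n = \Hom(N_n, \Q_p/\Z_p), \qquad N_n = \Z^{n+1}/\Z , \]
where $N_\bullet$ is the nerve of the group $\Z$. The maps $B\Lambda^n \to BA^n$
are $p$-adic equivalences, so we obtain a pointed map
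\begin{equation}\label{kummerclass}
S^1 = B\Z \to \Tot (BA^\bullet)_{\hat p} \simeq \Tot (B\Lambda^\bullet)_{\hat p}.
\end{equation}
It is a $p$-completion, because $\Z \to A^\bullet$ is a resolution. Assembly now
gives a map
\[ \Sigma^\infty_+ S^1 \otimes E(\cC) \to \Tot E(\cC[\Lambda^\bullet]) \]
over $E(\cC)$. Passing to fibers over $E(\cC)$ and looping defines $\tau \colon
E \to TE$.
\end{construction}

The functors $E \mapsto TE$ and $E \mapsto E[\tau^{-1}]$ are exact and preserve
localizing invariants. In the colimit defining $E[\tau^{-1}]$, the map $T^jE \to
T^{j+1}E$ is the operator $\tau$ of the functor $T^jE$.

\begin{definition}
We call $E$ \emph{periodic} on $\cR$ if $\tau \colon E \to TE$ is an equivalence
there; in that case $E \simeq E[\tau^{-1}]$. We say that $E$ satisfies
\emph{Kummer descent} at $\cC$ if $E(\cC[\Z]) \to \Tot E(\cC[A^\bullet])$ is an
equivalence.
\end{definition}

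\begin{lemma}\label{formal}
Let $Z$ and $E$ be functors from $\cR$ to $p$-complete spectra.
\begin{enumerate}
\item If the values of $Z$ are uniformly bounded above, then $Z[\tau^{-1}] = 0$.
\item If $Z[\tau^{-1}] = 0$ and $E$ is periodic, then the mapping spectrum
$\map(Z,E)$ vanishes.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), each application of $T$ lowers the upper bound by at least one. For
(2), the composite of any map $Z \to \Sigma^n E$ with the equivalence $\Sigma^nE
\to \Sigma^n E[\tau^{-1}]$ factors through $Z[\tau^{-1}]$.
\end{proof}

\begin{proposition}\label{kummerperiodic}
Let $E$ be a localizing invariant such that $M \mapsto E(\cC[M])$ commutes with
filtered colimits of commutative monoids. If $E$ satisfies Kummer descent at
$\cC$, then $\tau \colon E(\cC) \to TE(\cC)$ is an equivalence.
\end{proposition}
\begin{proof}
Given an abelian group $A$ with a homomorphism $\deg \colon A \to \Q$, let
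$A_+$, $A_-$, $A_0$ consist of the elements of degree $\geq 0$, $\leq 0$, $=0$
respectively. Killing the elements of nonzero degree defines ring retractions
$\mathbb{S}[A_\pm] \to \mathbb{S}[A_0]$. Set $\mathrm{Nil}_\pm(A) =
\fib(E(\cC[A_\pm]) \to E(\cC[A_0]))$; this is functorial in $(A, \deg)$.

The fundamental theorem for localizing invariants \cite{Sau,KK} states that, for
an infinite cyclic subgroup $D \subset \Q$, assembly and the two inclusions give
an equivalence
\[ \big(\Sigma^\infty_+ BD \otimes E(\cC)\big) \oplus \mathrm{Nil}_+(D) \oplus
\mathrm{Nil}_-(D) \simeq E(\cC[D]). \]
Passing to the colimit, this also holds for $D = \Z[1/p]$, where the first
summand becomes $E(\cC)$. Applying it with $\cC[\Lambda^n]$ in place of $\cC$,
we find that the natural cosimplicial map
\[ E(\cC[\Lambda^\bullet]) \oplus \mathrm{Nil}_+(A^\bullet) \oplus
\mathrm{Nil}_-(A^\bullet) \to E(\cC[A^\bullet]) \]
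is an equivalence. By naturality, $E(\cC[\Z]) \to \Tot E(\cC[A^\bullet])$ is the
direct sum of the two maps $\mathrm{Nil}_\pm(\Z) \to \Tot
\mathrm{Nil}_\pm(A^\bullet)$ and of the map $\Sigma^\infty_+ S^1 \otimes E(\cC)
\to \Tot E(\cC[\Lambda^\bullet])$ from Construction~\ref{bott}. Hence the last
of these is an equivalence.
\end{proof}

\subsection{Kummer descent for $\TC$}

We will use two facts about a connective cyclotomic spectrum $X$. First,
$\TC(X)$ is the equalizer of two natural maps $X^{hS^1} \rightrightarrows
X^{tS^1}$ \cite{NS}. Second, $X \mapsto \TC(X)/p$ commutes with all colimits of
such $X$ \cite[Sec.~2]{CMM}. In particular $\TC$, and therefore $\Sel$, commutes
with filtered colimits of connective rings.

\begin{proposition}\label{TCkummer}
The invariant $\TC$ satisfies Kummer descent at every connective $E_1$-ring $R$.
\end{proposition}
\begin{proof}
Let $P = \THH(\mathbb{S}[\Z])$ and $Q = \THH(\mathbb{S}[\Z[1/p]])$, and let $J =
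\fib(P \to Q)$. The cosimplicial spectrum $\THH(R[A^\bullet])$ is the \v{C}ech
nerve of $P \to Q$ tensored with $\THH(R)$. Modulo $p$, the fiber of the map
from $\THH(R[\Z])$ to its $(n-1)$st partial totalization is therefore
\[ Y_n = \THH(R)/p \otimes J^{\otimes_P n}. \]
This is a bounded below spectrum with $S^1$-action, and the transition maps are
induced by $J \to P$.

For an abelian group $D$ we have $\THH(\mathbb{S}[D]) = \Sigma^\infty_+(D \times
BD)$. The components indexed by $\Z \subset \Z[1/p]$ form an $S^1$-equivariant
$P$-module summand $Q'$ of $Q$. So $J \to P$ factors equivariantly through $I =
\fib(P \to Q')$. Since $B\Z[1/p]$ is $p$-adically contractible, $I$ is
$p$-adically a sum of copies of $\Sigma\mathbb{S}$, and in particular
$1$-connective. Thus $Y_{n+m} \to Y_n$ factors equivariantly through $Y_n
\otimes_P I^{\otimes_P m}$, whose connectivity tends to infinity with $m$.

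It follows that the towers $\{Y_n\}$ and $\{(Y_n)_{hS^1}\}$ have pro-zero
homotopy groups, and so have trivial limits. The vanishing of the first limit
gives $\varprojlim Y_n^{hS^1} = 0$. The norm sequence then gives $\varprojlim
Y_n^{tS^1} = 0$. Hence $\TC^-$ and $\TP$ satisfy Kummer descent at $R$, and so
does $\TC$.
\end{proof}

\subsection{Invariants of the generic fiber}

Here we isolate the properties of the fiber of the cyclotomic trace that we
need. An \emph{isogeny} is an injection of torsion-free commutative rings whose
cokernel is killed by a power of $p$.

\begin{definition}
A localizing invariant $F$ of $\Z$-linear categories is \emph{generic} if its
restriction to torsion-free commutative rings commutes with filtered colimits
and inverts isogenies.
\end{definition}

If $F$ is generic, then so are $L_{K(1)}F$ and $F(B \otimes -)$, for any
torsion-free commutative ring $B$.

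\begin{example}\label{exinvertible}
If $\cC$ is $\Z[1/p]$-linear and $E$ is a localizing invariant commuting with
filtered colimits, then $E(\cC \otimes_{\Z} -)$ is generic.
\end{example}

\begin{example}\label{exinv}
Let $\Kinv = \fib(K \to \TC)$. On connective rings, $\Kinv$ commutes with
filtered colimits, and it inverts maps which are surjective on $\pi_0$ with
nilpotent kernel \cite{DGM}. Moreover, it carries a pullback square of
connective rings $R_0 = R_1 \times_{R_3} R_2$ to a pullback square whenever
$\pi_0(R_1 \otimes_{R_0} R_2) \cong \pi_0 R_3$ \cite[Th.~3.3]{LT}.

For a discrete associative ring $R$, we claim that
\[ F_R = \fib\big( \Kinv(R \otimes_{\Z} -) \to \Kinv(R \otimes_{\Z}
\mathbb{F}_p \otimes_{\Z} -) \big) \]
is generic. Indeed, let $B \to B'$ be an isogeny. For $N \gg 0$, $\mathfrak{a} =
p^N B'$ is an ideal of both rings, contained in $pB$. The functor $\Kinv(R
\otimes_{\Z} -)$ preserves the pullback $B = B/\mathfrak{a}
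\times_{B'/\mathfrak{a}} B'$, and it inverts $B/\mathfrak{a} \to B/p$ and
$B'/\mathfrak{a} \to B'/p$. Hence $F_R(B) \simeq F_R(B')$.
\end{example}

From now on, write $\cO = \Z[\zeta_{p^\infty}]$ and $F_*(B) = \pi_*(F(B)/p)$.
For a profinite set $S$, let $C(S,-)$ denote locally constant functions. If $F$
is generic and $B$ is torsion-free and commutative, then $F_*(C(S,B)) = C(S,
F_*(B))$.

Let $\Gamma = \Delta \times (1+2p)^{\Z} \subset \Z_p^\times$, where $\Delta$ is
the torsion subgroup. If $(G,H)$ is $(\Z_p^\times, \Gamma)$ or $(\Z_p, \Z)$ and
$M$ is a discrete $p$-power torsion $G$-module, then restriction is an
isomorphism
\begin{equation}\label{cts}
H^*_{\mathrm{cts}}(G, M) \cong H^*(H, M).
\end{equation}

The next result is of the type studied by Mathew in \cite[Sec.~6]{Mat}, and the
proof uses the same idea.

\begin{proposition}\label{localdescent}
Let $F$ be a generic invariant with $K(1)$-local values.
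\begin{enumerate}
\item The map $F(\Z) \to F(\cO)^{h\Gamma}$ is an equivalence.
\item $F$ satisfies Kummer descent at $\Z$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $(B,G,H)$ be either $(\cO, \Z_p^\times, \Gamma)$ or $(\cO[t^{\pm
1/p^\infty}], \Z_p, \Z)$, with the Galois action of $G$ on $B$. For a finite
continuous $G$-set $S$, put $B_S = C(S,B)^G$. A surjection $S' \to S$ induces a
finite faithfully flat map $B_S \to B_{S'}$. Its \v{C}ech nerve maps by
isogenies to the rings attached to the \v{C}ech nerve of $S' \to S$. Since
$K(1)$-local localizing invariants satisfy finite flat descent
\cite[Th.~5.1]{CMNN}, the presheaf $S \mapsto F(B_S)$ is a sheaf.

This sheaf is a module over $S \mapsto L_{K(1)}K(B_S)$, which by
\cite[Th.~1.1]{BCM} is $S \mapsto L_{K(1)}K(B_S[1/p])$. The latter is
hypercomplete, because $L_{K(1)}K$ is an \'etale hypersheaf on any qcqs scheme
of finite Krull dimension whose residue fields have bounded virtual mod $p$
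cohomological dimension \cite[Th.~7.14]{CM}. For a profinite group of finite
virtual $p$-cohomological dimension, a $p$-local sheaf of modules over a
hypercomplete sheaf of rings is hypercomplete \cite[Cor.~4.28]{CM}. So $S
\mapsto F(B_S)$ is hypercomplete, with stalk $F(B)$. By \cite[Lem.~3.3]{BCM},
whose proof applies equally to $\Z \subset \Z_p$, passing to the stalk with its
$H$-action is fully faithful on $p$-complete hypersheaves. Therefore
\[ F(B^G) \simeq F(B)^{hH}. \]

The first case is (1). In the second case, $\cO[A^\bullet]$ is the \v{C}ech
nerve of $B^G \to B$, and it maps to $C(G^\bullet, B)$ by filtered colimits of
isogenies. By \eqref{cts}, restriction from $G$ to $H$ gives an equivalence
$\Tot F(\cO[A^\bullet]) \simeq F(B)^{hH}$. So $F$ satisfies Kummer descent at
$\cO$. To deduce (2), take homotopy fixed points under $\Gamma$ and apply (1) to
$F(\Z[t^{\pm 1}] \otimes -)$ and to each $F(\Z[A^n] \otimes -)$.
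\end{proof}

\subsection{The calculation over $\Z[\zeta_{p^\infty}]$}

Let $\mu \subset \cO^\times$ be the group of $p$-power roots of unity, and fix
an isomorphism $\Q_p/\Z_p \cong \mu$. If $\cC$ is $\cO$-linear, then $B\mu$ acts
on $\cC$. So $E(\cC)$ is a module over $\Sigma^\infty_+ B\mu$ for any functor
$E$ on $\Z$-linear categories. The action is given by assembly followed by the
map induced by $\cO[\mu] \to \cO$.

\begin{construction}[Comparison with the Bott element]\label{evaluation}
Each simplex $s \in N_n$ defines a character $\Lambda^n \to \mu$, and hence a
functor $\cC[\Lambda^n] \to \cC$. Together these give a cosimplicial map
$E(\cC[\Lambda^\bullet]) \to \prod_{N_\bullet} E(\cC)$, and thus a map
\[ e \colon TE(\cC) \to \Omega \Map_*(B\Z, E(\cC)) = \Omega^2 E(\cC), \]
natural in $E$ and in the $\cO$-linear category $\cC$. By naturality of
assembly, $e \circ \tau$ is multiplication by the class $\beta \colon S^1 \wedge
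B\Z \to (B\mu)_{\hat p}$ adjoint to
\[ S^1 \xrightarrow{\eqref{kummerclass}} \Tot (B\Lambda^\bullet)_{\hat p} \to
\Map_*(B\Z, (B\mu)_{\hat p}). \]
We have $(B\Lambda^n)_{\hat p} = K(\Hom(N_n, \Z_p), 2)$. The second map is
induced by the inclusion of the linear $\Z_p$-valued cochains on $N_\bullet$
into all reduced cochains, which is an isomorphism on $H^1$. So $\beta$
generates $\pi_2 (B\mu)_{\hat p} \cong \Z_p$; it is a Bott element.
\end{construction}

\begin{proposition}\label{overO}
Let $F$ be generic. Then $e \colon T^{j+1}F(\cO) \to \Omega^2 T^jF(\cO)$ is an
equivalence for all $j \geq 0$, and
\[ F[\tau^{-1}](\cO) \simeq F(\cO)[\beta^{-1}] \simeq L_{K(1)}F(\cO). \]
\end{proposition}
\begin{proof}
Let $B$ be a torsion-free commutative $\cO$-algebra. The character group of
$\Lambda^n$ is $N_n \otimes \Z_p$, and the Fourier transform $B[\Lambda^n] \to
C(N_n \otimes \Z_p, B)$ is a filtered colimit of isogenies. So
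$F_*(B[\Lambda^\bullet])$ is the complex of continuous cochains on $\Z_p$ with
values in the trivial module $F_*(B)$, and the cosimplicial map defining $e$
restricts these cochains to $\Z$. By \eqref{cts}, $e \colon TF(B) \to \Omega^2
F(B)$ is an equivalence. These rings $B$ are stable under $B \mapsto
B[\Lambda^n]$. By induction, $T^jF \simeq \Omega^{2j}F$ on them, and the first
assertion follows by naturality of $e$.

The maps $\tau$ and $e$ between the spectra $T^jF(\cO)$ commute with $\beta$,
and $e\tau = \beta$. As $e$ is invertible, we also have $\tau e = \beta$. Hence
each $\tau$ becomes an equivalence after inverting $\beta$, and $\beta$ is
invertible on the colimit. This identifies the colimit with
$F(\cO)[\beta^{-1}]$.

By Snaith's theorem \cite{Sna}, $(\Sigma^\infty_+ B\mu)[\beta^{-1}] \simeq
KU_{\hat p}$, so $F(\cO)[\beta^{-1}]$ is $K(1)$-local. Finally, $\beta$ is a
unit in $L_{K(1)}K(\cO)$ \cite[Prop.~3.5]{BCM}, so $F(\cO) \to
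F(\cO)[\beta^{-1}]$ is a $K(1)$-equivalence.
\end{proof}

\subsection{Descent to $\Z$}

A generic invariant need not satisfy descent along $\Z \to \cO$. The key point
is that it does so after one application of $T$.

\begin{proposition}\label{free}
If $F$ is generic and $j \geq 1$, then $T^jF(\Z) \to T^jF(\cO)^{h\Gamma}$ is an
equivalence.
\end{proposition}
\begin{proof}
The spectrum $T^jF(B)$ is obtained by limits from the functor $A \mapsto
F(B[A])$ on groups $A \cong (\Q_p/\Z_p)^r$, and this process kills constant
functors. So we may replace $F(B[A])$ by $\widetilde F(B[A]) = \fib(F(B[A]) \to
F(B))$. By the homotopy fixed point spectral sequence, it suffices to show that
\begin{equation}\label{acyclic}
H^0(\Gamma, \widetilde F_*(\cO[A])) = \widetilde F_*(\Z[A]), \qquad
H^s(\Gamma, \widetilde F_*(\cO[A])) = 0 \quad \text{for } s > 0.
\end{equation}

Let $G = \Z_p^\times$, and put $\cO_S = C(S, \cO)^G$ for a profinite $G$-set
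$S$. Let $V = \Hom(A, \mu) \cong \Z_p^r$, on which $G$ acts by scalars. The
Fourier transform $\Z[A] \to \cO_V$ is a filtered colimit of isogenies. For each
$m$, write $\cO_V = \cO_{p^mV} \times B_m$, where $B_m = \cO_{V \setminus
p^mV}$. Since $\varinjlim_m \cO_{p^mV} = \Z$, we obtain
\[ \widetilde F_*(\Z[A]) = \varinjlim_m F_*(B_m), \qquad
\widetilde F_*(\cO[A]) = \varinjlim_m F_*(B_m \otimes \cO), \]
where the transition maps are inclusions of summands.

There is a continuous $G$-map $V \setminus p^mV \to G$, sending a vector to the
unit part of its first coordinate of minimal valuation. Thus $B_m$ is an algebra
over $\cO_G = \cO$. The resulting $G$-equivariant map $B_m \otimes \cO \to C(G,
B_m)$ is again a filtered colimit of isogenies. Hence
\[ F_*(B_m \otimes \cO) = C(G, F_*(B_m)), \]
with $G$ acting by translation. By \eqref{cts}, the $\Gamma$-cohomology of this
module is $F_*(B_m)$, concentrated in degree zero. As the cohomology of $\Gamma$
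commutes with filtered colimits, \eqref{acyclic} follows.
\end{proof}

\begin{lemma}\label{two}
Let $F$ be generic, and put $X_j = T^jF(\cO)$ and $X_\infty = \varinjlim X_j$.
Then $\varinjlim X_j^{h\Gamma} \simeq X_\infty^{h\Gamma}$.
\end{lemma}
\begin{proof}
Homotopy fixed points under $\Z$, or under a finite group of order prime to $p$,
commute with colimits. This settles odd $p$. For $p = 2$ it remains to treat
$\Delta = C_2$, acting by complex conjugation. By the norm sequence, it is
enough to show that $\varinjlim X_j^{tC_2} = 0$ and $X_\infty^{tC_2} = 0$.

Complex conjugation exchanges the characters attached to $s$ and $-s$ in $N_n$.
So Construction~\ref{evaluation} is $C_2$-equivariant if $B\Z$ is regarded as
the sign sphere $S^\sigma$. We thus have an equivariant map $\beta \colon
S^{1+\sigma} \to (B\mu)_{\hat 2}$ and, by Proposition~\ref{overO}, equivariant
equivalences $e \colon X_{j+1} \simeq \Omega^{1+\sigma} X_j$ with $e\tau =
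\beta$.

Restricting $\beta$ along $a \colon S^0 \to S^\sigma$ gives a class $y \in
\pi_1((B\mu)_{\hat 2}^{hC_2})$. This space of fixed points is a simplicial
abelian group, so $y$ is represented by a homomorphism from the circle group. It
therefore defines circle actions on the $X_j$, compatible with $C_2$ and with
the maps $\tau$, and $y$ acts as the associated degree one operator. This
operator satisfies $y^2 = \eta y$. Since $\eta^4 = 0$, we get $y^5 = 0$ on
$\pi_* X_j^{tC_2}$ for all $j \leq \infty$.

The cofiber of $a$ is a free cell, so $a$ induces equivalences on Tate
constructions. From $y = a^* e \tau$ we see that $y$ and $\tau$ have the same
kernel on $\pi_* X_j^{tC_2}$. As they commute, $y^5 = 0$ implies $\tau^5 = 0$,
and so $\varinjlim X_j^{tC_2} = 0$. On $X_\infty$ the map $\beta$ is an
equivalence. So $y = a^*\beta$ is both invertible and nilpotent on $\pi_*
X_\infty^{tC_2}$, which must vanish.
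\end{proof}

\begin{theorem}\label{generic}
For every generic invariant $F$, the map $F(\Z) \to F[\tau^{-1}](\Z)$ is a
$K(1)$-localization.
\end{theorem}
\begin{proof}
There are equivalences under $F(\Z)$
\[ F[\tau^{-1}](\Z) \simeq \varinjlim_j T^jF(\cO)^{h\Gamma} \simeq
F[\tau^{-1}](\cO)^{h\Gamma} \simeq (L_{K(1)}F(\cO))^{h\Gamma} \simeq
L_{K(1)}F(\Z), \]
by Proposition~\ref{free}, Lemma~\ref{two}, Proposition~\ref{overO} and
Proposition~\ref{localdescent}(1) respectively.
\end{proof}

\subsection{The main result}

We can now prove Theorem~\ref{mainintro}, in the following more precise form.

\begin{theorem}\label{main}
Let $\cC$ be a $\Z[1/p]$-linear category, or the category of perfect complexes
on a connective $E_1$-ring or on a qcqs scheme. Then $\Sel$ satisfies Kummer
descent at $\cC$, and the maps
\[ K[\tau^{-1}](\cC) \longrightarrow \Sel[\tau^{-1}](\cC) \longleftarrow
\Sel(\cC) \]
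are equivalences.
\end{theorem}
\begin{proof}
The cofibers of all the maps in question are localizing invariants, and so
satisfy Zariski descent. This reduces the case of schemes to that of rings. Let
$\cR$ consist of the categories in the two remaining cases. For $\cC \in \cR$,
we claim:
\begin{enumerate}
\item[(a)] $\TC$ and $L_{K(1)}\Kinv$ satisfy Kummer descent at $\cC$;
\item[(b)] $\Kinv(\cC) \to \Kinv[\tau^{-1}](\cC)$ is a $K(1)$-localization.
\end{enumerate}
On $\Z[1/p]$-linear categories $\TC$ vanishes. There the claims follow from
Example~\ref{exinvertible}, Proposition~\ref{localdescent}(2) and
Theorem~\ref{generic}.

Now let $\cC = \perf(R)$ with $R$ connective. The assertion about $\TC$ is
Proposition~\ref{TCkummer}. The other assertions only involve the spectra
$\Kinv(R[A])$, so we may replace $R$ by $\pi_0R$. Consider the fiber sequence
\[ F_R \to \Kinv(R \otimes_{\Z} -) \to F'_R, \qquad F'_R = \Kinv(R \otimes_{\Z}
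\mathbb{F}_p \otimes_{\Z} -), \]
from Example~\ref{exinv}. The values of $F'_R$ are modules over
$K(\mathbb{F}_p) \simeq H\Z_p$, so $L_{K(1)}F'_R = 0$. The augmentation ideal of
$\mathbb{F}_p[A]$ is nilpotent for a finite abelian $p$-group $A$. Passing to
colimits, $F'_R(\Z[A]) \simeq F'_R(\Z)$ for every $p$-power torsion abelian
group $A$, and hence $T^jF'_R(\Z) = 0$ for $j \geq 1$. So (a) and (b) follow
from Proposition~\ref{localdescent}(2) and Theorem~\ref{generic}, applied to
$L_{K(1)}F_R$ and $F_R$.

By (a) and Proposition~\ref{kummerperiodic}, all three terms of the fiber
sequence
\[ L_{K(1)}\Kinv \to \Sel \to \TC \]
satisfy Kummer descent and are periodic on $\cR$. In particular $\Sel \simeq
\Sel[\tau^{-1}]$. The fiber of $K \to \Sel$ agrees with that of $\Kinv \to
L_{K(1)}\Kinv$. After inverting $\tau$, the latter becomes a map under $\Kinv$
between two $K(1)$-localizations of $\Kinv$, by (b). It is therefore an
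equivalence.
\end{proof}

\subsection{Complements}

\begin{proof}[Proof of Corollary~\ref{TCintro}]
For a finite abelian $p$-group $A$, the kernel of $\pi_0R[A] \to \pi_0R$ is
nilpotent. So $\Kinv(R[\Lambda^\bullet])$ is constant and $T\Kinv(R) = 0$. The
trace thus induces an equivalence $TK(R) \simeq T\TC(R)$. By
Propositions~\ref{kummerperiodic} and~\ref{TCkummer}, $\tau \colon \TC(R) \to
T\TC(R)$ is also an equivalence. Naturality of $\tau$ with respect to the trace
gives the last assertion.
\end{proof}

Over $\Z[1/p]$ we obtain a converse to Thomason's theorem: descent along the
Kummer cover already forces an invariant to be $K(1)$-local.

\begin{corollary}
Let $E$ be a $p$-complete localizing invariant of $\Z[1/p]$-linear categories
which commutes with filtered colimits. Then $E[\tau^{-1}] \simeq L_{K(1)}E$, and
$E$ satisfies Kummer descent if and only if its values are $K(1)$-local.
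\end{corollary}
\begin{proof}
Apply Theorem~\ref{generic} and Proposition~\ref{localdescent}(2) to
Example~\ref{exinvertible}, and use Proposition~\ref{kummerperiodic}.
\end{proof}

\begin{remark}\label{connective}
By Lemma~\ref{formal}(1), Theorem~\ref{main} remains true if $K$ is replaced by
the $p$-completion of any connective cover $K_{\geq N}$. So all of $\Sel$,
including its negative homotopy groups, is determined by $K$-theory in
arbitrarily high degrees. Also, the categories satisfying the conclusions of
Theorem~\ref{main} have the two-out-of-three property in localization sequences
and are stable under semiorthogonal summands. They therefore include all
admissible subcategories of $\perf(X)$ for $X$ qcqs.
\end{remark}

\begin{question}\label{question}
Both $K[\tau^{-1}]$ and $\Sel$ are localizing invariants of arbitrary stable
$\infty$-categories. Do they always agree? When $p$ is not invertible, our proof
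uses connectivity twice: in Proposition~\ref{TCkummer}, and through the
properties of $\Kinv$ in Example~\ref{exinv}.
\end{question}

\section{Kummer descent and \'etale descent}

We turn to Theorem~\ref{descentintro}. Mapping spectra in this section are
formed in functors on $\cR_k$, passing to a larger universe if necessary. The
universal property is a formal consequence of the previous section.

\begin{proposition}\label{universal}
If $E$ is periodic on $\cR_k$, then
\[ \map(\Sel, E) \simeq \map(K, E) \simeq \map(K_{\geq 0}, E). \]
\end{proposition}
\begin{proof}
By Theorem~\ref{main} and Remark~\ref{connective}, the cofibers of $K_{\geq 0}
\to K \to \Sel$ vanish after inverting $\tau$. Now apply Lemma~\ref{formal}(2).
\end{proof}

To deduce \'etale descent, we will express the failure of Galois descent for $E$
as a mapping spectrum into $E$. This uses the following form of the universal
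property of $K$-theory \cite{BGT}. For $\cD \in \cR_k$, put $K^{\cD}(\cC) =
K_{\geq 0}(\Fun_k(\cD, \cC))$.

\begin{lemma}\label{yoneda}
For a localizing invariant $E$ of $k$-linear categories and $\cD \in \cR_k$,
evaluation on the identity functor gives an equivalence $\map(K^{\cD}, E) \simeq
E(\cD)$, natural in $\cD$.
\end{lemma}
\begin{proof}
We recall the argument, to see that it takes place within $\cR_k$. The $m$th
term of Waldhausen's $S_\bullet$-construction is corepresented by the category
$\mathcal{S}^m$ of perfect modules over the ring of upper triangular $m \times
m$ matrices over $\mathbb{S}$. Thus
\[ K^{\cD} = \varinjlim_n \Sigma^{-n} \Sigma^\infty \big| \Map(\cD \otimes
(\mathcal{S}^\bullet)^{\otimes n}, -) \big| , \]
and all the corepresenting objects lie in $\cR_k$. The Yoneda lemma gives
\[ \map(K^{\cD}, E) \simeq \varprojlim_n \Sigma^n \Tot E(\cD \otimes
(\mathcal{S}^\bullet)^{\otimes n}). \]
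By additivity, $\Tot E(\cD' \otimes \mathcal{S}^\bullet) \simeq \Omega E(\cD')$
for every $\cD'$. So this tower is constant with value $E(\cD)$.
\end{proof}

\begin{lemma}\label{codescent}
Let $B \to B'$ be a Galois extension of commutative rings with finite group $G$.
Let $R$ be a connective $B$-algebra and put $R' = R \otimes_B B'$. Then
restriction of scalars induces an equivalence $\Sel(R')_{hG} \simeq \Sel(R)$.
\end{lemma}
\begin{proof}
For any localizing invariant $F$, the composite
\[ F(R')_{hG} \to F(R) \to F(R')^{hG} \]
is the norm map. For $F = L_{K(1)}\Kinv$, the second map is an equivalence by
finite flat descent \cite[Th.~5.1]{CMNN}, and the norm is an equivalence by
$K(1)$-local Tate vanishing \cite{HS}. For $F = \THH$, both are equivalences
because $\THH(R') \simeq \THH(R) \otimes_B B'$ by \'etale base change \cite{GH}.
So in either case the first map is an equivalence. Since $\TC$ commutes with
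colimits of connective cyclotomic spectra, it follows that $\TC(R')_{hG} \simeq
\TC(R)$. We conclude by the fiber sequence $L_{K(1)}\Kinv \to \Sel \to \TC$.
\end{proof}

\begin{theorem}\label{etale}
Let $E$ be a $p$-complete localizing invariant of $\Z$-linear categories which
is periodic on $\cR_{\Z}$. Then $E$ is an \'etale sheaf on commutative rings.
\end{theorem}
\begin{proof}
Localizing invariants are Nisnevich sheaves, and a Nisnevich sheaf with descent
along finite Galois extensions is an \'etale sheaf; see \cite[App.~A]{CMNN} and
\cite[Th.~B.7.6.1]{SAG}. So fix a $G$-Galois extension $B \to B'$, and regard
$E$ as a periodic functor on $\cR_B$.

Let $\rho \colon \cR_B \to \cR_B$ be the functor $- \otimes_B B'$. Since $B'$ is
finite \'etale over $B$, we have $\Fun_B(\perf(B'), \cC) \simeq \rho(\cC)$, and
the forgetful functor from this category to $\cC$ is restriction of scalars. For
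a functor $Z$ on $\cR_B$, let $\Phi(Z)$ be the cofiber of $(Z \circ \rho)_{hG}
\to Z$. By Lemma~\ref{yoneda},
\[ \fib\big( E(B) \to E(B')^{hG} \big) \simeq \map(\Phi(K_{\geq 0}), E). \]

Now take $Z = \fib(K_{\geq 0} \to \Sel)$. By Lemma~\ref{codescent}, $\Phi(\Sel)
= 0$, so $\Phi(K_{\geq 0}) \simeq \Phi(Z)$. We know that $Z[\tau^{-1}] = 0$. As
$\rho$ preserves the colimits defining $\cC \mapsto \cC[A]$, we also have $(Z
\circ \rho)[\tau^{-1}] = Z[\tau^{-1}] \circ \rho = 0$. By Lemma~\ref{formal}(2),
both $\map(Z,E)$ and $\map(Z \circ \rho, E)^{hG}$ vanish. Hence $\map(\Phi(Z),
E) = 0$, and $E(B) \simeq E(B')^{hG}$.
\end{proof}

An invariant as in Theorem~\ref{descentintro} is periodic on $\cR_{\Z}$ by
Proposition~\ref{kummerperiodic}. Its two assertions therefore follow from
Proposition~\ref{universal} and Theorem~\ref{etale}, and Theorem~\ref{main}
shows that $\Sel$ is such an invariant.

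\end{document}
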